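\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Cmax}{C^*_{\max}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\cond}{\operatorname{cond}}
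\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Prim}{\operatorname{Prim}}

\begin{document}
\title{C$^*$-algebras not determined by their lattice of C$^*$-covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that every separable C$^*$-algebra not of type I is the only C$^*$-cover of continuum many of its subalgebras. No two of these are isomorphic and none is isomorphic to a C$^*$-algebra, even algebraically. The property passes to all quotients, and in that form it characterizes the failure of type I. In particular, a separable C$^*$-algebra which is simple or has real rank zero is determined by its lattice of C$^*$-covers if and only if it is of type I. An exact criterion is also found when all irreducible representations are finite-dimensional. In the nuclear case the subalgebras are amenable, so there are separable amenable operator algebras that are not isomorphic to C$^*$-algebras.
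\end{abstract}

\maketitle

\section{Introduction}

Can a C$^*$-algebra be recognized among all operator algebras from its lattice of C$^*$-covers? That lattice is a single point. So the question is whether a C$^*$-algebra can have a proper subalgebra which generates it and which cannot be made to generate anything else. Which C$^*$-algebras have such subalgebras? How different can these subalgebras be from the C$^*$-algebra, and from each other?

The smallest C$^*$-cover of an operator algebra is the C$^*$-envelope of Arveson \cite{Arv} and Hamana \cite{Hamana}, and the largest was studied by Blecher \cite{Blech}. The covers form a complete lattice by work of Hamidi \cite{Hamidi} and Thompson \cite{Thompson}. Humeniuk and Ramsey \cite{HR} compared four ways in which two such lattices may agree. They proved that even the strongest, lattice intertwining, does not imply completely isometric isomorphism. Their explicit examples of this are finite-dimensional, and are isomorphic as Banach algebras. They asked whether a non-selfadjoint algebra can have a one point lattice \cite[Question 3.1]{HR}, and considered this unlikely for simple algebras.

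Humeniuk, Ramsey and Scherer \cite{HRS} answered that question affirmatively in two ways: with a subalgebra of the C$^*$-algebra of a universal contraction, and with a direct limit in which Shilov ideals are repeatedly adjoined. They also proved that the lattice of a separable algebra has either one or continuum many points. Theirs is the closest earlier work. In their examples the C$^*$-algebra comes out of the construction, whereas here it is prescribed.

In Section 2 we take any separable C$^*$-algebra $\B$ not of type I and construct subalgebras $\A_\lambda\subseteq\B$, for $\lambda>1$, whose only C$^*$-cover is $\B$, Theorem \ref{thm:cover}. All of them are therefore lattice intertwined with $\B$. They are unital when $\B$ is unital and simple when $\B$ is simple.

In Section 3 we prove that the $\A_\lambda$ are pairwise non-isomorphic as complex algebras and that none is isomorphic to a C$^*$-algebra, Theorem \ref{thm:noniso}. If $\B$ is nuclear then they are amenable, Theorem \ref{thm:amenable}. Whether every amenable operator algebra is isomorphic to a C$^*$-algebra is an old problem. The answer is yes for commutative algebras, by Marcoux and Popov \cite{MP}, and Choi, Farah and Ozawa \cite{CFO} found a nonseparable counterexample. To our knowledge the separable case has remained open, and these two theorems settle it in the negative. Example \ref{ex:limit} is a short explicit counterexample which does not depend on the construction in Section 2.

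Section 4 contains the converse. A separable C$^*$-algebra fails to be of type I exactly when it has a proper subalgebra whose image in every quotient has that quotient as its only cover, Theorem \ref{thm:main}. For algebras that are simple or of real rank zero the quotients need not be mentioned, so being determined by the lattice is equivalent to being of type I. This equivalence is false in general, and Theorem \ref{thm:fdi} gives the correct criterion when all irreducible representations are finite-dimensional. We do not decide which of the remaining type I algebras are determined by their lattices, and we do not treat nonseparable algebras.

\section{A one point lattice in a given C*-algebra}

We first fix terminology; see \cite{BLM} and \cite[Section 2]{HR} for background. Operator algebras are norm closed and need not be unital, and ideals are closed and two-sided. A \textbf{representation} of an operator algebra is a completely contractive homomorphism into some $B(H)$, and $*$-representations may be degenerate. A \textbf{C$^*$-cover} of $\A$ is a C$^*$-algebra generated by the range of a given completely isometric homomorphism of $\A$. Up to equivalence, the covers are the quotients of $\Cmax(\A)$ by \textbf{boundary ideals}, those for which the quotient map is completely isometric on $\A$. Two algebras are \textbf{lattice intertwined} if there is an isomorphism of their lattices of covers which is implemented by $*$-isomorphisms commuting with the quotient maps.

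\begin{definition}
Let $\A$ be a closed subalgebra of a C$^*$-algebra $\B$.
\begin{itemize}
\item[(1)] We write $\B=\Cmax(\A)$ if $\A$ generates $\B$ and every representation of $\A$ extends to a $*$-representation of $\B$. If in addition $\B$ has no nonzero boundary ideal, then $\B$ is the \textbf{only cover} of $\A$.
\item[(2)] For an ideal $\J$ of $\B$, we write $\A_\J$ for the closure of the image of $\A$ in $\B/\J$.
\item[(3)] We say that $\B$ is \textbf{determined by its lattice} if every operator algebra lattice intertwined with $\B$ is completely isometrically isomorphic to $\B$.
\end{itemize}
\end{definition}

A representation of a C$^*$-algebra is automatically a $*$-representation. Hence $\B$ is determined by its lattice if and only if it is not the only cover of any proper subalgebra.

For the rest of this section, $\B$ is separable and not of type I. By Glimm's theorem \cite{Glimm} it has an irreducible representation $\rho$ on a separable space $H$ with $\rho(\B)\cap K(H)=\{0\}$. Fix $\lambda>1$ and put
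\[
T=[1,\lambda],\qquad \K=C(T,K(\bbC^2\otimes H)),\qquad \rho_0(b)=1_2\otimes\rho(b),
\]
where $\rho_0(b)$ is regarded as a constant function on $T$. For a finite-dimensional subspace $L\subseteq H$, let $\K_L=C(T,B(\bbC^2\otimes L))\subseteq\K$.

We will perturb $\rho_0$ so that every element of $\K$ occurs as a value of the perturbation. The shifting argument in the first lemma is familiar from Voiculescu's work on homotopy and quasidiagonality \cite{Voi2}. Combining almost central unitaries with Kadison transitivity, as in the second, is in the spirit of \cite{KOS}.

\begin{lemma}\label{lem:matrix}
Let $k\in\K_L$ be a selfadjoint contraction and let $\varepsilon>0$. There are a finite-dimensional Hilbert space $N$, a unit vector $\nu_0\in N$, a selfadjoint contraction $\beta\in B(N\otimes L)$ vanishing on $\nu_0\otimes L$, and selfadjoint $h_1,\dots,h_m\in C(T,B(\bbC^2\otimes N))$ such that $w=e^{ih_m}\cdots e^{ih_1}$ satisfies
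\[
\|(w\otimes1_L)(1_2\otimes\beta)(w\otimes1_L)^*-1_2\otimes\beta-k\|<\varepsilon.
\]
Here $k$ acts on $\bbC^2\otimes\nu_0\otimes L$.
\end{lemma}

\begin{proof}
Extend $k$ to $[0,\lambda]$ by $k(s)=sk(1)$ for $s\le1$. Choose $0=s_0<\dots<s_m=\lambda$ so that $k$ varies by less than $\varepsilon/2$ on each $[s_{j-1},s_j]$. Put $k_j=k(s_j)$, so $k_0=0$. Let
\[
N=\bbC\nu_0\oplus N_1\oplus\dots\oplus N_m,\qquad \beta=0\oplus k_1\oplus\dots\oplus k_m,
\]
where each $N_j$ is a copy of $\bbC^2$.

Fix a unit vector $f\in\bbC^2$. The subspaces $G_0=\bbC^2\otimes\nu_0$ and $G_j=f\otimes N_j$ of $\bbC^2\otimes N$ are mutually orthogonal copies of $\bbC^2$. Each $G_j\otimes L$ reduces $1_2\otimes\beta$, which acts there as $k_j$. Let
\[
h_j(s)=\theta_j(s)\begin{pmatrix}0&-i\\ i&0\end{pmatrix}\quad\text{on }G_0\oplus G_j,
\]
and let $h_j(s)$ be zero on the orthogonal complement. Here $\theta_j$ is a continuous real function equal to $0$ on $[0,s_{j-1}]$ and to $\pi/2$ on $[s_j,\lambda]$.

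Suppose that $s\in[s_{j-1},s_j]$. Conjugation by the first $j-1$ rotations changes the block diagonal $(k_0,\dots,k_m)$ into
\[
(k_{j-1},k_0,\dots,k_{j-2},k_j,\dots,k_m).
\]
The next rotation mixes the blocks $k_{j-1}$ and $k_j$, and the later ones are trivial. Replacing both of these blocks by $k(s)$ costs less than $\varepsilon/2$ and gives an operator which commutes with that rotation. This operator is within $\varepsilon/2$ of $(k(s),k_1,\dots,k_m)$, as required.
\end{proof}

\begin{lemma}\label{lem:step}
Let $F\subseteq\B$ be finite, let $k\in\K_L$ be a selfadjoint contraction and let $\varepsilon>0$. There are a finite-dimensional $L'\supseteq L$, a unitary $u\in1+\K_{L'}$ and a selfadjoint contraction $b\in\B$ such that $\rho(b)L=0$,
\[
\|u\rho_0(b)u^*-\rho_0(b)-k\|<\varepsilon,\quad\text{and}\quad \|u\rho_0(x)u^*-\rho_0(x)\|<\varepsilon\ \text{ for }x\in F.
\]
\end{lemma}

\begin{proof}
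Assume that $F=F^*$. Take $N,\beta,h_j,w$ from Lemma \ref{lem:matrix}, and let $\nu_0,\dots,\nu_r$ be an orthonormal basis of $N$. Let $\eta>0$. A quasicentral approximate unit provides a finite rank positive contraction $e$ on $H$ which is the identity on $L$ and satisfies $\|[e,\rho(x)]\|<\eta$ for $x\in F$. Let $L_1$ be its range.

By Voiculescu's theorem \cite{Voi1}, $\rho$ is approximately unitarily equivalent to its infinite multiple. So there are isometries $W_1,W_2,\dots$ on $H$ with orthogonal ranges and $\|[W_p,\rho(x)]\|<\eta$ for $x\in F$. With $W_0=1$ we get $\|[W_peW_q^*,\rho(x)]\|<3\eta$.

Now $\|P_{L_1}W_p\|\to0$. Hence, for large $n$, the isometry $[W_{n+1},\dots,W_{n+r}]$ restricted to $L_1^r$ is as close as we like to an isometry into $L_1^\perp$. This gives isometries $v_0,\dots,v_r:L_1\to H$ with orthogonal ranges, $v_0$ being the inclusion, such that
\[
\|[v_pev_q^*,\rho(x)]\|<4\eta\qquad(x\in F,\ 0\le p,q\le r).
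\]
Define an isometry $V:N\otimes L_1\to H$ by $V(\nu_p\otimes\xi)=v_p\xi$, and let $L'$ be its range. Put
\[
\hat h_j=(1_2\otimes V)(h_j\otimes e)(1_2\otimes V)^*,\qquad u=e^{i\hat h_m}\cdots e^{i\hat h_1}.
\]
Each $\hat h_j$ has the form $\sum_{p,q}h_j^{pq}\otimes v_pev_q^*$ with $h_j^{pq}\in C(T,M_2)$. Therefore
\[
\|[u,\rho_0(x)]\|\le 4\eta(r+1)^2\sum_j\|h_j\|\qquad(x\in F),
\]
which is less than $\varepsilon$ if $\eta$ was chosen small enough.

Extend $\beta$ by zero to $N\otimes L_1$. Kadison's transitivity theorem gives a selfadjoint $b\in\B$ with $\rho(b)=V\beta V^*$ on $L'$. Since $L'$ reduces $\rho(b)$, we may truncate $b$ to a contraction by functional calculus. Also $\rho(b)L=0$, because $L=V(\nu_0\otimes L)$.

The subspaces $V(N\otimes L)$, $V(N\otimes(L_1\ominus L))$ and $(L')^\perp$, tensored with $\bbC^2$, reduce both $u$ and $\rho_0(b)$. On the first, these operators are $w\otimes1_L$ and $1_2\otimes\beta$. On the second $\rho_0(b)=0$, and on the third $u=1$. The remaining estimate is thus the one in Lemma \ref{lem:matrix}.
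\end{proof}

\begin{proposition}\label{prop:path}
There is a $*$-homomorphism $\Phi:\B\to C(T,B(\bbC^2\otimes H))$ such that, writing $\sigma_s(b)=\Phi(b)(s)$ and $\Delta=\Phi-\rho_0$,
\begin{itemize}
\item[(i)] $\ker\sigma_s=\ker\rho$ for all $s\in T$,
\item[(ii)] $\Delta(\B)=\K$, and
\item[(iii)] for each $k\in\K$ there is a bounded sequence $(b_n)$ in $\B$ with $\Delta(b_n)\to k$ in norm and $\rho(b_n)\to0$ strongly.
\end{itemize}
\end{proposition}

\begin{proof}
Let $(x_n)$ be dense in $\B$ and let $(\xi_n)$ be an orthonormal basis of $H$. Choose selfadjoint contractions $k_n\in\bigcup_L\K_L$ so that every tail of $(k_n)$ is dense in the set of selfadjoint contractions of $\K$.

Start with $U_0=1$ and $L_0=\{0\}$. Given a unitary $U_{n-1}\in1+\K_{L_{n-1}}$, choose a finite-dimensional $L$ containing $L_{n-1}$ and $\xi_1,\dots,\xi_n$, with $k_n\in\K_L$. Apply Lemma \ref{lem:step} with
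\[
k=U_{n-1}^*k_nU_{n-1},\qquad F=\{x_1,\dots,x_n,b_1,\dots,b_{n-1}\},\qquad\varepsilon=2^{-n}
\]
to obtain $L_n$, $u$ and $b_n$, and put $U_n=U_{n-1}u$. Since $\rho(b_n)$ is selfadjoint and vanishes on $L$, the unitary $U_{n-1}$ commutes with $\rho_0(b_n)$. So
\[
\|U_n\rho_0(b_n)U_n^*-\rho_0(b_n)-k_n\|<2^{-n}.
\]

The norm limit $\Phi(x)=\lim_nU_n\rho_0(x)U_n^*$ exists for all $x\in\B$. It satisfies (i), and $\Delta(\B)\subseteq\K$. Moreover $\|\Delta(b_n)-k_n\|<2^{1-n}$ and $\rho(b_n)\to0$ strongly. Passing to subsequences gives (iii) for selfadjoint contractions, and the general case follows by linearity. In particular, the image of the unit ball under $\Delta$ is dense in a ball of $\K$. Thus $\Delta$ is onto, by successive approximation.
\end{proof}

The non-selfadjoint ingredient is a matrix algebra renormed by diagonal similarities. Infinite tensor products of algebras of this kind were studied by Phillips \cite{Phillips}.

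\begin{lemma}\label{lem:R}
Let $d\ge2$, let $D_s=\diag(1,\dots,1,s)\in M_d$, and let
\[
\R_d=\{s\mapsto D_saD_s^{-1}\mid a\in M_d\}\subseteq C(T,M_d).
\]
Then $C(T,M_d)=\Cmax(\R_d)$.
\end{lemma}

\begin{proof}
The algebra $\R_d$ is generated by the constants $M_{d-1}\oplus\bbC$ together with $x=se_{d1}$ and $y=s^{-1}e_{1d}$. As $x^*x=s^2e_{11}$, it generates $C(T,M_d)$ as a C$^*$-algebra.

Let $\theta$ be a representation of $\R_d$, which we may take to be unital. It is a $*$-representation on $M_{d-1}\oplus\bbC$. The operator $\theta(x)$ maps the range $E$ of $\theta(e_{11})$ onto the range of $\theta(e_{dd})$, with inverse $\theta(y)$. Since $\|x\|=\lambda$ and $\|y\|=1$, we have $\theta(x)=vh$, where $v$ is a unitary between these ranges and $1\le h\le\lambda$ on $E$. Use $v$ and the $\theta(e_{j1})$, $j<d$, to identify the whole space with $\bbC^d\otimes E$. Then $a\otimes g\mapsto a\otimes g(h)$ is a $*$-representation of $M_d\otimes C(T)$ extending $\theta$.
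\end{proof}

Write $\R=\R_2$, and let $D_s$ also denote $D_s\otimes1_H$. Our algebra is
\[
\A_\lambda=\{b\in\B\mid\sigma_s(b)=D_s\sigma_1(b)D_s^{-1}\text{ for all }s\in T\}=\Phi^{-1}(\R\otimes B(H)).
\]
It is a closed subalgebra of $\B$. It contains $\ker\rho$, and also the unit of $\B$ if there is one. The surjectivity of $\Delta$ lets us compute its bidual, which we identify with its weak$^*$ closure in $\B^{**}$. A tilde will denote the weak$^*$ continuous extension of a map to the bidual.

\begin{lemma}\label{lem:bidual}
There is a central projection $z\in\B^{**}$ such that $\tilde\Phi$ annihilates $1-z$ and identifies $z\B^{**}$ with $\K^{**}=C(T,M_2)^{**}\mathbin{\bar\otimes}B(H)$. Under this identification,
\[
\A_\lambda^{**}=(1-z)\B^{**}\oplus(\R\otimes B(H)).
\]
The irreducible representations $\pi$ with $\tilde\pi(z)=0$ separate the points of $\B$.
\end{lemma}

\begin{proof}
Both $\Phi$ and $\rho_0$ take values in the multiplier algebra of $\K$. So they extend to normal $*$-homomorphisms $\B^{**}\to\K^{**}$, and
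\[
\Delta^{**}(x)=\tilde\Phi(x)-1\otimes\tilde\rho(x)\qquad(x\in\B^{**}).
\]
Given $k\in\K$, a weak$^*$ cluster point $x$ of the sequence in Proposition \ref{prop:path}(iii) has $\tilde\rho(x)=0$ and $\tilde\Phi(x)=k$. Hence $\tilde\Phi$ maps $\ker\tilde\rho$ onto $\K^{**}$. Define $z$ by $\ker\tilde\Phi=(1-z)\B^{**}$. The unit of $\ker\tilde\rho$ then dominates $z$, so $\tilde\rho(z)=0$.

Since $\rho_0(\B)\subseteq\R\otimes B(H)$, the algebra $\A_\lambda$ is the kernel of the surjection
\[
\B\xrightarrow{\ \Delta\ }\K\longrightarrow\K/(\R\otimes K(H)).
\]
By the closed range theorem, $\A_\lambda^{**}$ is the kernel of the second adjoint of this map. That kernel consists of those $x$ with $\Delta^{**}(x)\in\R\otimes B(H)$, or equivalently $\tilde\Phi(x)\in\R\otimes B(H)$. This is the stated formula.

Finally, $z\ker\rho=\{0\}$ by Proposition \ref{prop:path}(i). So every irreducible representation which is nonzero on $\ker\rho$ annihilates $z$. Together with $\rho$, these separate the points of $\B$.
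\end{proof}

In particular, $\sigma_s(\A_\lambda)$ is weak$^*$ dense in $B(\bbC^2\otimes H)$ for every $s$, and each $\sigma_s$ is irreducible.

\begin{theorem}\label{thm:cover}
The C$^*$-algebra $\B$ is the only cover of $\A_\lambda$. More generally, $\B/\J$ is the only cover of $(\A_\lambda)_\J$ for every ideal $\J$ of $\B$. The algebra $\A_\lambda$ is semisimple, and it is simple if $\B$ is simple.
\end{theorem}

\begin{proof}
Write $\A=\A_\lambda$. By Lemmas \ref{lem:R} and \ref{lem:bidual}, $\A^{**}$ generates $\B^{**}$ as a von Neumann algebra. So $\A$ generates $\B$.

Let $\theta$ be a representation of $\A$. It extends to a weak$^*$ continuous representation $\tilde\theta$ of $\A^{**}$ \cite[Section 2.5]{BLM}. The contractive idempotent $\tilde\theta(z)$ is a projection commuting with $\tilde\theta(\A^{**})$, so it splits $\theta$ into two summands. The summand $a\mapsto\tilde\theta((1-z)a)$ extends to the $*$-representation of $\B$ given by the same formula.

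For the other summand, $\tilde\theta$ gives a unital representation of $\R\otimes B(H)$ which is a normal $*$-representation on $1\otimes B(H)$. It therefore has the form $\theta'\otimes\id$ for a representation $\theta'$ of $\R$. By Lemma \ref{lem:R}, $\theta'$ extends to a $*$-representation $\pi$ of $C(T,M_2)$, and $(\tilde\pi\otimes\id)\circ\Phi$ extends this summand. Thus $\B=\Cmax(\A)$.

Suppose that a quotient map $q$ of $\B$ is isometric on $\A$. Then $q^{**}$ is isometric on $\A^{**}$. If $q(b)=0$, then $(1-z)b$ lies in $\A^{**}$ and is annihilated by $q^{**}$, so $(1-z)b=0$. The last part of Lemma \ref{lem:bidual} gives $b=0$. Hence $\B$ is the only cover of $\A$.

Now let $\J$ be an ideal of $\B$. If $\J\subseteq\ker\rho$, then $\rho$ and $\Phi$ descend to $\B/\J$ and keep the properties in Proposition \ref{prop:path}. The corresponding subalgebra is $\A/\J$, so the argument above applies to it.

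If $\J\not\subseteq\ker\rho$, then each $\sigma_s$ is nondegenerate on $\J$. Let $(e_i)$ be an increasing approximate unit of $\J$, and let $k\in\K$. The continuous functions $s\mapsto\|k(s)^*(1-\sigma_s(e_i))k(s)\|$ decrease to zero, uniformly by Dini's theorem. So $\Phi(e_i)k\to k$, which means that $z\in\J^{**}$. By Lemma \ref{lem:bidual}, $\A^{**}$ then maps onto $(\B/\J)^{**}$. An operator with surjective second adjoint is surjective, so $\A_\J=\B/\J$.

If $\pi$ is irreducible and $\tilde\pi(z)=0$, then $\tilde\pi(\A^{**})=B(H_\pi)$. The same fact about second adjoints gives $\pi(\A)\xi=H_\pi$ for every $\xi\ne0$. So $\A$ has a separating family of algebraically irreducible representations, and it is semisimple.

Lastly, a quotient of an operator algebra is an operator algebra. So every ideal of $\A$ is the kernel of a representation, and that representation extends to $\B$. If $\B$ is simple, the extension is faithful or zero.
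\end{proof}

\section{Isomorphism and amenability}

The biduals of the algebras $\A_\lambda$ are all isomorphic to von Neumann algebras. Nevertheless, $\lambda$ can be recovered from the ring and vector space structure of $\A_\lambda$. Write $\cond(S)=\|S\|\|S^{-1}\|$. We need two similarity theorems.
\begin{itemize}
\item[(P)] If $\psi$ is a unital completely bounded homomorphism of a unital operator algebra into $B(H)$, then $S\psi(\cdot)S^{-1}$ is completely contractive for some $S$ with $\cond(S)=\|\psi\|_{\cb}$ \cite[Theorem 9.1]{Paulsen}.
\item[(H)] A bounded homomorphism of a C$^*$-algebra into $B(H)$ which has a cyclic vector is completely bounded \cite{Haa1}.
\end{itemize}

\begin{definition}
An operator algebra $\C$ has \textbf{distortion at most $c$} if $\C^{**}$ has a unit of norm one and there are a von Neumann algebra $\M$ and an algebra isomorphism $j:\M\to\C^{**}$ with $\|j\|_{\cb}\le c$ and $\|j^{-1}\|_{\cb}<\infty$.
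\end{definition}

A C$^*$-algebra has distortion at most $1$. By Lemma \ref{lem:bidual}, $\A_\lambda$ has distortion at most $\sqrt\lambda$, by way of
\begin{equation}\label{eq:j}
\M=(1-z)\B^{**}\oplus B(\bbC^2\otimes H),\qquad
j(x\oplus y)=x\oplus\big(s\mapsto D_{s/\sqrt\lambda}\,y\,D_{s/\sqrt\lambda}^{-1}\big).
\end{equation}
The next result shows that no renorming can improve on this.

\begin{proposition}\label{prop:rigid}
Let $\A$ be an operator algebra, let $\lambda>1$, and let $H$ be infinite-dimensional. Suppose that there are representations $\sigma_1,\sigma_\lambda$ of $\A$ on $\bbC^2\otimes H$ and a homomorphism $\tau:\A\to B(H)/K(H)$ such that
\begin{itemize}
\item[(a)] $\sigma_\lambda=D_\lambda\sigma_1(\cdot)D_\lambda^{-1}$,
\item[(b)] $\sigma_1(\A)$ is weak$^*$ dense in $B(\bbC^2\otimes H)$,
\item[(c)] the image of $\sigma_1(a)$ modulo the compact operators is $1_2\otimes\tau(a)$, and
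\item[(d)] $\|\sigma_1^{(n)}(a)\|=\|\sigma_\lambda^{(n)}(a)\|=\|\tau^{(n)}(a)\|$ for all $n$ and all $a\in M_n(\A)$.
\end{itemize}
If $\A$ is isomorphic as a Banach algebra to an operator algebra of distortion at most $c$, then $\lambda\le c^2$.
\end{proposition}

\begin{proof}
Let $\theta:\C\to\A$ be the isomorphism, and let $j:\M\to\C^{**}$ be as in the definition. For $s\in\{1,\lambda\}$, let $\psi_s$ be the weak$^*$ continuous extension of $\sigma_s\theta$ to $\C^{**}$. By (a) and (b), $\psi_s$ is unital and $\psi_sj$ is cyclic. So $\psi_s$ is completely bounded by (H), and (d) gives
\[
\kappa:=\|\psi_1\|_{\cb}=\|\psi_\lambda\|_{\cb}=\|\tau\theta\|_{\cb}<\infty.
\]
By (P) there are $S_s$ with $\cond(S_s)=\kappa$ such that $S_s\psi_s(\cdot)S_s^{-1}$ is completely contractive.

For a positive invertible $Q=(Q_{il})\in M_2(B(H))$, let $r(Q)$ be the essential norm of $Q_{22}$ divided by that of $Q_{11}$. We claim that
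\begin{equation}\label{eq:r}
r(S_s^*S_s)=1.
\end{equation}
Put $Q=S_s^*S_s$, and let $p_i$ be the image of $Q_{ii}$ in the Calkin algebra. For a contraction $x\in M_n(\C)$ we have
\[
\psi_s^{(n)}(x)^*(1_n\otimes Q)\psi_s^{(n)}(x)\le1_n\otimes Q.
\]
By (a) and (c), $\psi_s$ agrees on $\C$ with $1_2\otimes\tau\theta$ modulo the compact operators. Passing to the Calkin algebra and compressing to a diagonal corner shows that $p_i^{1/2}\tau\theta(\cdot)p_i^{-1/2}$ is completely contractive. Hence $\cond(p_i)\ge\kappa^2$. But the spectrum of $p_i$ lies in $[\kappa^{-2}\|Q\|,\|Q\|]$. This forces $\|p_1\|=\|p_2\|=\|Q\|$, proving \eqref{eq:r}.

The homomorphism $S_s\psi_sj(\cdot)S_s^{-1}$ of $\M$ has completely bounded norm at most $c$. By (P) it becomes a $*$-homomorphism after conjugation by some $X_s$ with $\cond(X_s)\le c$. So, with $Y_s=X_sS_sD_s$, both of the maps $Y_s\psi_1j(\cdot)Y_s^{-1}$ are $*$-representations of $\M$. They are irreducible by (b) and are intertwined by $Y_\lambda Y_1^{-1}$, which must then be a scalar multiple of a unitary. Consequently
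\[
r(Y_\lambda^*Y_\lambda)=r(Y_1^*Y_1).
\]

On the other hand, let $Q_s=D_sS_s^*S_sD_s$. Then $r(Q_s)=s^2$ by \eqref{eq:r}, and $\gamma_sQ_s\le Y_s^*Y_s\le c^2\gamma_sQ_s$ for some $\gamma_s>0$. Therefore
\[
c^{-2}\lambda^2\le r(Y_\lambda^*Y_\lambda)=r(Y_1^*Y_1)\le c^2.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:noniso}
Let $\B$ be a separable C$^*$-algebra not of type I. The algebras $\A_\lambda\subseteq\B$, $\lambda>1$, are pairwise non-isomorphic as complex algebras, and none of them is isomorphic to a C$^*$-algebra.
\end{theorem}

\begin{proof}
Proposition \ref{prop:rigid} applies to $\A_\lambda$, with $\tau$ the image of $\rho$ in the Calkin algebra. Indeed, (a) holds by definition, (b) by Lemma \ref{lem:bidual}, and (c) by Proposition \ref{prop:path}(ii). Condition (d) holds because $\sigma_1$, $\sigma_\lambda$ and $\tau$ are $*$-homomorphisms of $\B$ with the same kernel.

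Since $\A_\lambda$ is semisimple, every isomorphism of a Banach algebra onto it is bounded, by Johnson's theorem \cite{Joh1}. An isomorphism with a C$^*$-algebra would then give $\lambda\le1$. An isomorphism with $\A_\mu$ gives $\lambda\le\mu$, and by symmetry $\lambda=\mu$.
\end{proof}

The same abundance occurs for every lattice that comes from a separable algebra.

\begin{corollary}
For every separable operator algebra $\C$ there are continuum many pairwise non-isomorphic separable operator algebras which are lattice intertwined with one another and whose lattices are isomorphic to that of $\C$.
\end{corollary}

\begin{proof}
Take $\B$ to be the CAR algebra. By the description of the covers of a direct sum in \cite[Section 2]{HR}, the covers of $\C\oplus\A_\lambda$ are the algebras $\mathcal D\oplus\B$ with $\mathcal D$ a cover of $\C$, and the morphisms are the identity on $\B$. So these algebras are all lattice intertwined, with the lattice of $\C$.

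If $\C\oplus\A_\mu\cong\C\oplus\A_\lambda$, then $\A_\mu\cong p(\C\oplus\A_\lambda)$ for a central idempotent $p$. Distinct commuting idempotents are at distance at least $1$, so there are only countably many such $p$. By Theorem \ref{thm:noniso}, each isomorphism class arises from only countably many $\mu$.
\end{proof}

Recall that a Banach algebra $\A$ is \textbf{amenable} if and only if it has a bounded approximate diagonal, or equivalently a virtual diagonal \cite{Joh2}. The latter is an element $\omega\in(\A\mathbin{\hat\otimes}\A)^{**}$ with $a\omega=\omega a$ and $a\,\mathsf m^{**}(\omega)=a$ for all $a\in\A$, where $\mathsf m$ is the multiplication map. The following proof is Haagerup's argument for C$^*$-algebras, transported by \eqref{eq:j}.

\begin{theorem}\label{thm:amenable}
If $\B$ is separable, nuclear and not of type I, then $\A_\lambda$ is amenable, with a virtual diagonal of norm at most $\lambda$. In particular, there are simple, unital, separable, amenable operator algebras which are not isomorphic to any C$^*$-algebra.
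\end{theorem}

\begin{proof}
Write $\A=\A_\lambda$. Since $\B^{**}$ is injective, so is the algebra $\M$ in \eqref{eq:j}. By \cite[Theorem 2.1]{Haa2} there is a mean $m$ on the set of isometries of $\M$ such that
\[
\int W(xu^*,u)\,dm(u)=\int W(u^*,ux)\,dm(u)
\]
for all $x\in\M$ and all separately weak$^*$ continuous bilinear forms $W$ on $\M$.

Let $V$ be a bounded bilinear form on $\A$, and let $\Lambda:\A\to\A^*$ be the associated operator. Up to isomorphism, $\Lambda^{**}$ maps the C$^*$-algebra $\M$ into its dual. Every such operator is weakly compact \cite{Akemann}, so $\Lambda$ is weakly compact. Thus $V$ has a unique separately weak$^*$ continuous extension $\tilde V$ to $\A^{**}$, and it has the same norm. Define
\[
\omega(V)=\int\tilde V(j(u^*),j(u))\,dm(u).
\]
Then $\|\omega\|\le\|j\|^2\le\lambda$. As $j$ is weak$^*$ continuous, the identity for $m$ with $x=j^{-1}(a)$ gives $a\omega=\omega a$. Since $u^*u=1$, we also have $\mathsf m^{**}(\omega)=1$.

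For the last statement, take $\B$ to be the CAR algebra and use Theorems \ref{thm:cover} and \ref{thm:noniso}.
\end{proof}

There is also an explicit example, for which amenability is immediate. It uses point evaluations in the manner of Goodearl \cite{Goodearl}.

\begin{example}\label{ex:limit}
Fix $\lambda>1$ and a dense sequence $(s_n)$ in $T$. Let $\C_n=\R\otimes M_{3^n}$, and let $\ev_s:\C_n\to M_{2\cdot3^n}$ be evaluation at $s$. The maps
\[
\C_n\ni a\longmapsto a\oplus\big(1_\R\otimes\ev_{s_n}(a)\big)\in\R\otimes(M_{3^n}\oplus M_{2\cdot3^n})\subseteq\C_{n+1}
\]
are unital completely isometric homomorphisms. Let $\A$ be the direct limit. Each $\C_n$ is the image of a full matrix algebra under an isomorphism of norm at most $\sqrt\lambda$, so it has a diagonal of norm at most $\lambda$. These form a bounded approximate diagonal for $\A$. Hence $\A$ is separable and amenable.

For fixed $s$, the evaluations $\ev_s$ fit together into a representation $\sigma_s$ of $\A$ on $\bbC^2\otimes\ell^2$. If $a\in\C_n$ has image $a_m$ in $\C_m$, then
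\[
\sigma_s(a)=\ev_s(a)\oplus\Big(1_2\otimes\bigoplus_{m\ge n}\ev_{s_m}(a_m)\Big).
\]
This gives (a) and (c) of Proposition \ref{prop:rigid}. Every contraction on $\bbC^2\otimes\bbC^{3^n}$ is $\ev_1(a)$ for some $a\in\C_n$ of norm at most $\lambda$, which gives (b). Finally, $\ev_{s_m}(a)$ is a summand of $\ev_{s_m}(a_m)$, and every tail of $(s_m)$ is dense in $T$. So $\tau$ and the $\sigma_s$ are completely isometric, which gives (d). Therefore $\A$ is not isomorphic as a Banach algebra to any C$^*$-algebra.
\end{example}

\section{What happens in type I?}

We now turn to the converse. The first two lemmas are standard. The first is a Hahn--Banach argument like the one used in \cite[Section 3]{HR}.

\begin{lemma}\label{lem:HB}
Let $\A$ be a closed subalgebra of a separable C$^*$-algebra $\B$, and let $b\in\B$. Suppose that, for every $*$-representation $\sigma$ of $\B$ on a separable space, each closed subspace invariant for $\sigma(\A)$ is invariant for $\sigma(b)$. Then $b\in\A$.
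\end{lemma}

\begin{proof}
Adjoin a new unit to $\B$. A bounded functional annihilating $\A+\bbC1$ has the form $\langle\sigma(\cdot)\xi,\eta\rangle$ for a unital $*$-representation $\sigma$ on a separable space. The closure of $\sigma(\A+\bbC1)\xi$ is invariant, contains $\xi$, and is orthogonal to $\eta$. So the functional annihilates $b$. Thus $b\in(\A+\bbC1)\cap\B=\A$.
\end{proof}

Suppose that $\B=\Cmax(\A)$, that $\sigma$ is a $*$-representation of $\B$, and that $M$ is semi-invariant for $\sigma(\A)$. The compression of $\sigma|_\A$ to $M$ extends uniquely to a $*$-representation of $\B$, which we denote by $\sigma_M$. A \textbf{path} of $*$-representations will always be point-norm continuous.

\begin{lemma}\label{lem:scale}
If $M$ is invariant, then $\sigma$ is joined by a path to $\sigma_M\oplus\sigma_{M^\perp}$. If $M$ is semi-invariant, then $\sigma$ is joined by a path to a $*$-representation having $\sigma_M$ as a summand.
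\end{lemma}

\begin{proof}
Write $\sigma|_\A$ in triangular form and multiply the off-diagonal corner by $t\in[0,1]$. The result is a homomorphism. It is completely contractive because it is a convex combination of $\sigma|_\A$ and its conjugate by $2P_M-1$. The extensions to $\B$ depend continuously on $t$, since $\A$ generates $\B$. For the second statement, apply the first twice.
\end{proof}

A representation is \textbf{maximal} if it is a direct summand of each of its dilations. Every representation has a maximal dilation \cite{DM}; in the non-unital case one first unitizes, using \cite{Meyer}. A direct summand of a maximal representation is maximal.

\begin{lemma}\label{lem:compact}
Let $\B=\Cmax(\A)$ be separable. If an ideal $\I$ of $\B$ is isomorphic to the compact operators on some Hilbert space, then $\I\subseteq\A$.
\end{lemma}

\begin{proof}
Let $\pi$ be the irreducible representation of $\B$ which is nonzero on $\I$, and let $e\in\I$ be a minimal projection. Every $*$-representation $\sigma$ of $\B$ is the sum of a multiple of $\pi$ and a representation vanishing on $\I$. The first part is absent exactly when $\sigma(e)=0$, and this condition is constant along paths. By Lemma \ref{lem:scale}, a maximal dilation of $\pi|_\A$ therefore contains $\pi$ as a summand. So $\pi|_\A$ is maximal.

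Now let $\sigma$ be any $*$-representation, and let $M$ be invariant for $\sigma(\A)$. Each copy of $\pi$ in $\sigma_M$ or $\sigma_{M^\perp}$ acts on a subspace which is semi-invariant for $\sigma(\A)$. By maximality that subspace reduces $\sigma$. Let $E\subseteq M$ and $E'\subseteq M^\perp$ be the closed spans of these subspaces.

On $(E\oplus E')^\perp$ the subspace $M\ominus E$ is invariant, and both diagonal compressions vanish on $\I$. By Lemma \ref{lem:scale}, $\sigma(\I)$ vanishes on $(E\oplus E')^\perp$. Hence $\sigma(\I)M\subseteq E\subseteq M$, and Lemma \ref{lem:HB} applies.
\end{proof}

Next is a theorem of Stone--Weierstrass type. The passage from countably many rectangles to finitely many in its proof is a known device from the theory of masa bimodules \cite{EKS}.

\begin{proposition}\label{prop:SW}
Let $\B=\Cmax(\A)$ be separable and of type I. Suppose that the closure of $(\pi\oplus\pi')(\A)$ contains $K(H_\pi)\oplus0$ whenever $\pi$ is irreducible, $\pi'$ is irreducible or zero, and $\ker\pi'\not\subseteq\ker\pi$. Then $\A=\B$.
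\end{proposition}

\begin{proof}
It suffices to show that $\sigma(\A)'=\sigma(\B)'$ for every $*$-representation $\sigma$ on a separable space. Indeed, if $M$ is invariant for $\sigma(\A)$, then its inclusion map intertwines $\sigma_M$ and $\sigma$ on $\A$. Applying the equality of commutants to $\sigma_M\oplus\sigma$ shows that it intertwines them on $\B$. So $M$ is invariant for $\sigma(\B)$, and $\A=\B$ by Lemma \ref{lem:HB}.

Let $Y$ be the standard Borel space consisting of the spectrum $\hat\B$ and one more point for the zero representation on $\bbC$. By \cite[Section 8.6]{Dixmier} we may write
\[
\sigma=\int_Y^\oplus\pi_y\otimes1\,d\mu(y)
\]
with $\mu$ finite. Let $E(S)\in\sigma(\B)'$ be the diagonal projection of a Borel set $S$. Choose a dense sequence $(a_n)$ in $\A$, and define Borel sets
\begin{align*}
U_n&=\{y\mid\|\pi_y(a_n^2-a_n)\|<\tfrac1{100}\text{ and }\tfrac12<\|\pi_y(a_n)\|<2\},\\
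V_n&=\{y\mid\|\pi_y(a_n)\|<\tfrac1{200}\}.
\end{align*}
Distinct points of $Y$ have distinct kernels. So, by hypothesis, the rectangles $U_n\times V_n$ and $V_n\times U_n$ cover the complement of the diagonal in $Y\times Y$.

Let $X\in\sigma(\A)'$. We claim that $Z=E(V_n)XE(U_n)$ is zero. If $\|x\|\le2$ and $\|x^2-x\|\le1/100$, then the binomial series shows that
\[
g(x)=\tfrac12+(x-\tfrac12)\big(1+4(x^2-x)\big)^{-1/2}
\]
is an idempotent within $1/10$ of $x$. Thus $g(\pi_y(a_n))$ is nonzero for $y\in U_n$ and zero for $y\in V_n$. Let $p$ be $g$ applied to the restriction of $\sigma(a_n)$ to the range of $E(U_n)$. Since $Z$ commutes with $\sigma(\A)$, we get $Zp=0$, and then $Z\sigma(a_m)p=0$ for all $m$.

Suppose that $\zeta$, in the range of $E(U_n)$, is orthogonal to the ranges of all $\sigma(a_m)p$. For almost every $y\in U_n$ we have
\[
\big(g(\pi_y(a_n))^*\pi_y(a_m)^*\otimes1\big)\zeta_y=0\quad\text{for all }m.
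\]
The closure of $\pi_y(\A)$ contains the compact operators, so $\zeta_y=0$. This proves that $Z=0$. The same argument with $X^*$ and $\A^*$ gives $E(U_n)XE(V_n)=0$.

Give $Y$ a Polish topology, with the same Borel sets, in which all $U_n$ and $V_n$ are clopen \cite[Section 13.A]{Kechris}. If $S$ and $S'$ are disjoint compact sets, then $S\times S'$ is covered by finitely many of our rectangles. So $S$ and $S'$ have finite Borel partitions such that each product of two pieces lies in one rectangle. Hence $E(S)XE(S')=0$. By inner regularity the same holds for all disjoint Borel sets.

It follows that $X$ commutes with every $E(S)$, so $X$ is decomposable. Almost every fibre $X_y$ commutes with $\pi_y(\A)\otimes1$. For $y\in\hat\B$ it then commutes with $K(H_{\pi_y})\otimes1$, and so with $\pi_y(\B)\otimes1$. Thus $X\in\sigma(\B)'$.
\end{proof}

For many C$^*$-algebras, being a maximal cover passes automatically to quotients. The hypothesis of the next lemma holds for simple algebras. It also holds whenever every ideal is generated by projections, and so for algebras of real rank zero.

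\begin{lemma}\label{lem:zero}
Suppose that $\B=\Cmax(\A)$ and that $\Prim\B$ has a basis of compact open sets. Then $\B/\J=\Cmax(\A_\J)$ for every ideal $\J$.
\end{lemma}

\begin{proof}
Let $\I$ be the ideal corresponding to a compact open set $W$. By compactness there are a positive $x\in\I$ and $\delta>0$ with $\|x+P\|>\delta$ for all $P\in W$. Every $*$-representation $\sigma$ therefore satisfies either $\sigma(\I)=0$ or $\|\sigma(x)\|>\delta$. So the condition $\sigma(\I)=0$ is constant along paths. Since $\J$ is generated by such ideals, so is the condition $\sigma(\J)=0$.

By Arveson's dilation theorem \cite{Arv}, applied to the unitizations, a representation of $\A_\J$ is the compression of a $*$-representation $\sigma$ of $\B/\J$ to a semi-invariant subspace $M$. Regard $\sigma$ as a $*$-representation of $\B$. Lemma \ref{lem:scale} shows that $\sigma_M(\J)=0$, so $\sigma_M$ gives the required extension to $\B/\J$.
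\end{proof}

We can now collect the results into the main theorem.

\begin{theorem}\label{thm:main}
Let $\B$ be a separable C$^*$-algebra. The following are equivalent.
\begin{itemize}
\item[(i)] $\B$ is not of type I.
\item[(ii)] There is a proper closed subalgebra $\A\subseteq\B$ such that $\B/\J$ is the only cover of $\A_\J$ for every ideal $\J$ of $\B$.
\item[(iii)] There are continuum many subalgebras as in (ii), no two of which are isomorphic as complex algebras and none of which is isomorphic to a C$^*$-algebra.
\end{itemize}
Each of these implies that
\begin{itemize}
\item[(iv)] $\B$ is not determined by its lattice.
\end{itemize}
If $\Prim\B$ has a basis of compact open sets, in particular if $\B$ is simple or has real rank zero, then all four statements are equivalent.
\end{theorem}

\begin{proof}
Theorems \ref{thm:cover} and \ref{thm:noniso} show that (i) implies (iii). Clearly (iii) implies (ii), and (ii) implies (iv).

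Suppose that $\B$ is of type I and that $\B/\J=\Cmax(\A_\J)$ for all $\J$. Let $\pi$ and $\pi'$ be as in Proposition \ref{prop:SW}. The nonzero ideal $\pi(\ker\pi')$ of $\pi(\B)$ contains $K(H_\pi)$. So $K(H_\pi)\oplus0$ is an ideal of $(\pi\oplus\pi')(\B)$. By Lemma \ref{lem:compact}, applied to this quotient of $\B$, it lies in the closure of $(\pi\oplus\pi')(\A)$. Hence $\A=\B$ by Proposition \ref{prop:SW}.

This proves that (ii) implies (i). Together with Lemma \ref{lem:zero}, it also proves that (iv) implies (i) under the additional hypothesis.
\end{proof}

\begin{corollary}
A simple separable C$^*$-algebra is determined by its lattice if and only if it is isomorphic to the compact operators on a Hilbert space. Every other one is the only cover of continuum many pairwise non-isomorphic simple operator algebras.
\end{corollary}

In general (iv) does not imply (i). The next theorem shows exactly what happens when the irreducible representations are finite-dimensional. An \textbf{arc} is a homeomorphic copy of $[0,1]$, and $\hat\B_d$ denotes the set of $d$-dimensional points of $\hat\B$. We use the standard facts \cite[Chapter 3]{Dixmier} that $\bigcup_{n\le d}\hat\B_n$ is closed, that $\hat\B_d$ is Hausdorff, and that $\pi\mapsto\|\pi(b)\|$ is lower semicontinuous on $\hat\B$ and continuous on $\hat\B_d$.

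\begin{theorem}\label{thm:fdi}
Let $\B$ be a separable C$^*$-algebra whose irreducible representations are all finite-dimensional. Then $\B$ fails to be determined by its lattice if and only if, for some $d\ge2$, the set $\hat\B_d$ contains an arc with empty interior in $\hat\B$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be such an arc. If a net in $\Gamma$ converges to $\pi\in\hat\B$, then a subnet converges to some $\gamma\in\Gamma$. So $\|\pi(b)\|\le\|\gamma(b)\|$ for all $b$, and $\pi=\gamma$. Thus $\Gamma$ is closed. The corresponding quotient $\B/\J$ is $d$-homogeneous over an interval, so it is isomorphic to $C(T,M_d)$ \cite{Fell}. The ideal $\J$ is essential because $\Gamma$ has empty interior.

Let $\A$ be the preimage of $\R_d$ in $\B$. It is a proper subalgebra which contains $\J$ and generates $\B$. As in \cite[Section 3]{HRS}, a representation of $\A$ is the direct sum of a part which is nondegenerate on $\J$ and a part which vanishes on $\J$. The first part extends to $\B$ because $\J$ is an ideal of $\B$, and the second extends by Lemma \ref{lem:R}. Every nonzero ideal of $\B$ meets $\J\subseteq\A$, so it is not a boundary ideal. Hence $\B$ is the only cover of $\A$.

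Conversely, suppose that $\B$ is the only cover of a proper subalgebra $\A$. We first find $\pi\in\hat\B_d$ and a non-scalar positive invertible $S\in M_d$ such that $S\pi(\cdot)S^{-1}$ is completely contractive on $\A$.

Suppose that $\pi(\A)\ne M_d$ for some irreducible $\pi$. Then $d\ge2$, and Burnside's theorem gives a nontrivial invariant subspace $M$. We may take $S=\frac12P_M+P_{M^\perp}$, by the proof of Lemma \ref{lem:scale}.

Otherwise, Proposition \ref{prop:SW} gives inequivalent irreducible $\pi$ and $\pi'$ such that the ideal $\pi(\A\cap\ker\pi')$ of $M_d$ is proper, and therefore zero. Then $\pi|_\A$ factors through the full matrix algebra $\pi'(\A)$, so $\pi'=S\pi(\cdot)S^{-1}$ on $\A$ for some invertible $S$. After replacing $\pi'$ by an equivalent representation, $S$ is positive. It is not scalar, since $\pi$ and $\pi'$ are inequivalent. In particular, $d\ge2$.

For $0\le t\le1$ put $\pi_t=S^t\pi(\cdot)S^{-t}$ on $\A$. The three lines theorem gives
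\begin{equation}\label{eq:three}
\|\pi_t^{(n)}(a)\|\le\max\{\|\pi_0^{(n)}(a)\|,\|\pi_1^{(n)}(a)\|\}\qquad(a\in M_n(\A)).
\end{equation}
So the $\pi_t$ extend to a path of $*$-representations of $\B$, and these are irreducible for small $t$. Diagonalize $S=\diag(\alpha_1,\dots,\alpha_d)$, and choose $a\in\A$ such that $\pi(a)=(a_{il})$ does not commute with $S$. The function
\[
t\longmapsto\operatorname{tr}\big(\pi_t(a)^*\pi_t(a)\big)=\sum_{i,l}|a_{il}|^2(\alpha_i/\alpha_l)^{2t}
\]
is strictly convex. Hence there is a compact interval on which the $\pi_t$ are irreducible and pairwise inequivalent. They form an arc $\Gamma\subseteq\hat\B_d$.

Suppose that $\Gamma$ contains a nonempty open subset of $\hat\B$. That set is infinite, and points of $\hat\B$ are closed. So we may remove from it the finitely many irreducible summands of $\pi_0$ and $\pi_1$, leaving the spectrum of a nonzero ideal $\I$. Both $\pi_0$ and $\pi_1$ vanish on $\I$, and every irreducible representation not vanishing on $\I$ is one of the $\pi_t$. By \eqref{eq:three}, $\I$ is a boundary ideal, which is a contradiction.
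\end{proof}

\begin{example}
Every separable commutative C$^*$-algebra is determined by its lattice, and so is $C([0,1],M_2)$. On the other hand, $C([0,1]^2,M_2)$ is not.
\end{example}

Two cases are left open. For the second, note that our construction produces continuum many inequivalent irreducible representations. It therefore cannot apply to the nonseparable counterexamples to Naimark's problem \cite{AW,Tanaka}.

\begin{question}
Which separable type I C$^*$-algebras, beyond those covered by Theorems \ref{thm:main} and \ref{thm:fdi}, are determined by their lattices? Can a nonseparable C$^*$-algebra which is not of type I be determined by its lattice?
\end{question}

\end{document}
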